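\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
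\newcommand{\fq}{\mathfrak q}
\newcommand{\be}{\mathbf e}
\newcommand{\bR}{\mathbf R}
\newcommand{\tX}{\widetilde X}
\newcommand{\dbb}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\QDM}{QDM}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Motivic comparison of F-bundles and applications]{Motivic comparison of F-bundles and application to the Fourier-Mukai invariance of quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

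\begin{abstract}
We prove that the big quantum $D$-module of a relatively minimal genus one fibration, taken at its generic point, depends only on the derived category of the generic fiber.
There is no restriction on the dimension, the degree of a multisection, or the singular fibers.
The proof combines a motivic comparison theorem for F-bundles with a new identity: derived equivalent genus one curves have the same class in the rational Grothendieck ring of varieties modulo $\bbL-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}

The genus zero Gromov-Witten invariants of a smooth complex projective variety $X$ are encoded in a flat meromorphic connection, called the big quantum $D$-module or the $A$-model \emph{F-bundle} of $X$.
Hinault, Li, Yu, Zhang and Zhang \cite{HLYZZ} identified the F-bundle of a flag variety with that of its mirror, by showing that both are the unique maximal unfolding of the same small equivariant F-bundle.
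The convergence and generic semisimplicity of this F-bundle were then proved in \cite{LLYZ}.

Mirror symmetry also predicts isomorphisms between the F-bundles of different varieties.
If $X$ and $Y$ are Fourier-Mukai partners, i.e.\ $D^b(X)\simeq D^b(Y)$, then they should be two large radius limits of one mirror family, and their quantum $D$-modules should agree after analytic continuation.
The two F-bundles are expanded around different points, so there is no common locus from which to unfold.

The prediction has been verified for several classes of birational partners, such as ordinary flops \cite{LLW} and toric wall-crossings \cite{CIJ}; see also \cite{KKPY} for birational Calabi-Yau manifolds.
For partners that are not birational, the evidence comes mainly from examples in which both sides can be computed, starting with the Pfaffian-Grassmannian pair \cite{Rodland,Tjotta}.

Genus one fibrations are a basic source of such partners in all dimensions.
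If $X\to B$ has a multisection of degree $N$, one replaces its generic fiber $C$ by $\Pic^a_C$, with $a$ prime to $N$ (see \cite{Bridgeland,BM}).
In the physics literature, the Gromov-Witten potentials of the two fibrations are expected to be related by a modular transformation \cite{KSS,Schimannek}, and this was studied in \cite{KSS} for many Calabi-Yau threefolds with $N=5$.
For general $N$ no explicit model is available.

\medskip
In this paper we prove the prediction for all genus one fibrations, in an algebraic form that does not require convergence.
The \emph{main observation} is that Fourier-Mukai duality for genus one curves follows from cut-and-paste relations, once we set $\bbL=1$ and allow rational coefficients.
Quantum cohomology is insensitive to both operations.

\subsection{Main results}

Let $B$ be an integral complex projective variety with an ample class $h$, and let $X\to B$ be a morphism from a smooth projective variety.
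We expand the quantum connection of $X$ around the generic point of its parameter space, and we record the degree of curves with respect to $h$ by a formal variable $T$.
The result is an F-bundle $\cF(X/B)$, with its Poincar\'e pairing, over a power series ring $\bbk_X\dbb{T,s}$, where $\bbk_X$ is a field (see Construction \ref{constr:A-model}).
Omitting $T$ gives the generic big quantum $D$-module $\cF(X)$.

We call two such F-bundles \emph{generically isomorphic} if they become isomorphic over a common extension of their coefficient fields.
This is an algebraic substitute for analytic continuation: two germs of one connected analytic family have the same expansion over the field of meromorphic functions.

\subsubsection{Motivic comparison theorem}

For a field $F$ of characteristic zero, write $\bbL=[\bbA^1]$ and
\[R(F)\coloneqq \big(K_0(\Var_F)\otimes\bbQ\big)/(\bbL-1).\]
The F-bundle $\cF(X/B)$ splits into \emph{blocks}, according to the eigenvalues of multiplication by the Euler vector field at $T=0$.
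A block is \emph{horizontal} if $h^{\dim B}$ acts nontrivially on it.
Blocks are compared up to \emph{stable isomorphism}, which means generic isomorphism after adding dummy variables.

\begin{theorem}[Motivic comparison, Theorem \ref{thm:comparison}]\label{thm:intro-comparison}
Let $X\to B$ and $Y\to B$ be surjective morphisms from connected smooth projective varieties, whose generic fibers have the same class in $R(\bbC(B))$.
\begin{enumerate}[wide]
\item $\cF(X/B)$ and $\cF(Y/B)$ have the same horizontal blocks, up to stable isomorphism.
\item If $K_X$ and $K_Y$ are nef over $B$, then $\cF(X/B)$ and $\cF(Y/B)$ are generically isomorphic, and so are $\cF(X)$ and $\cF(Y)$.
\end{enumerate}
\end{theorem}

This is a relative version of the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and like that theory it rests on Iritani's blowup theorem \cite{Iritani}.
The idea of comparing two varieties by showing that each has a single atom comes from \cite{KKPY}.
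For atoms as a motivic measure, see also \cite{Gyenge}.
Working over $B$ allows us to disregard the singular fibers.

\subsubsection{Application to Fourier-Mukai partners}

The core of the paper is the following identity.

\begin{theorem}[Derived equivalent curves, Theorem \ref{thm:curves}]\label{thm:intro-curves}
Let $C$ and $C'$ be genus one curves over a field $F$ of characteristic zero.
If $D^b(C)\simeq D^b(C')$ over $F$, then $[C]=[C']$ in $R(F)$.
\end{theorem}

Kuznetsov and Shinder \cite{KS} asked when the difference of two derived equivalent varieties is killed by a power of $\bbL$.
For genus one curves of degree five, this stronger property was proved by Shinder and Zhang \cite{SZ}.
Theorem \ref{thm:intro-curves} holds in every degree, and together with Theorem \ref{thm:intro-comparison} it gives our main result.

\begin{theorem}[Fourier-Mukai invariance, Theorem \ref{thm:main}]\label{thm:intro-main}
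Let $X\to B$ and $Y\to B$ be genus one fibrations with smooth projective total spaces, such that $K_X$ and $K_Y$ are nef over $B$.
If the generic fibers are derived equivalent over $\bbC(B)$, then the big quantum $D$-modules of $X$ and $Y$, with their Poincar\'e pairings, are generically isomorphic.
\end{theorem}

The nefness assumption holds, for instance, for Calabi-Yau manifolds.
Without it, the conclusion still holds for the horizontal blocks.

To prove Theorem \ref{thm:intro-curves}, we consider pairs consisting of a bundle on $C$ and a section, and we cross all the walls of their stability parameter.
This technique is due to Thaddeus \cite{Thaddeus} in rank two, and its motivic form in higher rank is due to Mozgovoy and Reineke \cite{MR}.
The usual formulas invert $\bbL-1$, so we have to work with varieties rather than stacks, and to keep track of Brauer classes.
The outcome is a universal expression for a class $\Omega_{r,d}$, attached to rank $r$ and degree $d$, in terms of the symmetric powers of $C$.
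Its quadratic part is given by the second Bernoulli polynomial (Proposition \ref{prop:universal}).
On the other hand, $\Omega_{r,d}$ depends on $r$ only through $\gcd(r,d)$.
Comparing these two facts yields enough linear relations among the classes $[\Pic^a_C]$ to force them to be equal.

We do not prove the prediction for arbitrary derived equivalences.
We also do not address complex analytic convergence, and we do not identify our isomorphism with an explicit modular transformation.

\section{F-bundles and the motivic comparison theorem}

\subsection{Grothendieck rings}

All fields have characteristic zero.
For a scheme $S$ of finite type over a field, set $R(S)\coloneqq(K_0(\Var_S)\otimes\bbQ)/(\bbL-1)$.

\begin{remark}\label{rem:pointwise}
We use the following standard facts.
\begin{enumerate}[wide]
\item If $S$ is integral with function field $F$, then $R(F)$ is the colimit of $R(U)$ over the dense open subsets $U\subset S$.
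By noetherian induction, for any $S$, an element of $R(S)$ vanishes if its restriction to every residue field vanishes.
\item A morphism that is bijective on points with values in every field is a piecewise isomorphism, so its source and target have the same class.
\item An algebraic space of finite type over $S$ has a class in $R(S)$, defined by stratifying it into schemes.
\end{enumerate}
\end{remark}

\subsection{F-bundles and their blocks}

Let $\bbk\supset\bbC$ be an algebraically closed field, and let $s=(s_i)$ be a finite set of variables.
We use the algebraic formulation of \cite{HLYZZ}, adding a logarithmic direction and a pairing.

\begin{definition}[F-bundle]
An \emph{F-bundle} over $\bbk\dbb{T,s}$ is a $\bbZ/2$-graded free $\bbk\dbb{T,s,u}$-module $\cH$ of finite rank, together with
\begin{enumerate}
\item a flat $\bbk$-linear connection $\nabla$, such that $u\nabla_{\partial_{s_i}}$, $u\nabla_{T\partial_T}$ and $u^2\nabla_{\partial_u}$ preserve $\cH$ and its grading, and
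\item a pairing with values in $\bbk\dbb{T,s,u}$, sesquilinear with respect to $u\mapsto -u$.
\end{enumerate}
F-bundles can be pulled back along any substitution $s=f(T,w)$ with $f(0,0)=0$.
We call $f$ a \emph{submersion} if its Jacobian $\partial f/\partial w$ at the origin is surjective.
Two F-bundles are \emph{isomorphic} if one is identified with the pullback of the other along a substitution with invertible Jacobian.
\end{definition}

The three operators in (1) induce endomorphisms $\mu(\partial_{s_i})$, $\mathrm H$ and $\mathrm K$ of the fiber $H\coloneqq\cH/(T,s,u)\cH$.
Pullback does not change $\mathrm H$ or $\mathrm K$.

\begin{definition}[Generic and stable isomorphism]
Two F-bundles, with coefficient fields $\bbk$ and $\bbk'$, are \emph{generically isomorphic} if they become isomorphic after base change along $\bbC$-embeddings of $\bbk$ and $\bbk'$ into a common algebraically closed field.
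They are \emph{stably isomorphic} if they become isomorphic after such a base change followed by pullback along submersions.
\end{definition}

Both are equivalence relations, because field extensions can be amalgamated, and because a submersion is a coordinate projection in suitable coordinates.

\begin{lemma}\label{lem:destabilize}
Two stably isomorphic F-bundles for which $\mu$ is injective are generically isomorphic.
\end{lemma}

\begin{proof}
After base change we have $f^*\cH\simeq f'^*\cH'$, for submersions $f$ and $f'$ with the same source.
The Jacobians of $f$ and $f'$ have the same kernel, namely the kernel of $\mu$ for the common pullback.
If $j$ is a section of $f$, it follows that $f'\circ j$ has invertible Jacobian, and $\cH\simeq(f'\circ j)^*\cH'$.
\end{proof}

The next lemma is the classical formal splitting lemma; compare the spectral decomposition in \cite{HYZZ}.

\begin{lemma}\label{lem:blocks}
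The decomposition of $H$ into generalized eigenspaces of $\mathrm K$ lifts uniquely to a decomposition of $\cH$ preserved by $\nabla$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis adapted to the decomposition of $H$, and write $u^2\nabla_{\partial_u}=u^2\partial_u+U$.
The operator $[\mathrm K,\cdot]$ is invertible on off-diagonal blocks, and $u^2\partial_u$ raises the $(T,s,u)$-adic order.
So successive gauge transformations make $U$ block diagonal.
For $\xi=\partial_{s_i}$ or $T\partial_T$, let $A$ be the off-diagonal part of the matrix of $u\nabla_\xi$.
Flatness gives $[U,A]+u^2\partial_uA-uA=0$, and the term of lowest order shows that $A=0$.
In the same way, any endomorphism commuting with $\nabla_{\partial_u}$ is block diagonal, which gives uniqueness.
\end{proof}

We call the summands, with the restricted pairing, the \emph{blocks} of $\cH$.
Their formation commutes with base change and pullback.

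\subsection{The generic $A$-model F-bundle}

Fix an integral complex projective variety $B$ and an ample class $h$.
We also write $h$ for its pullback to any $B$-variety.

\begin{construction}\label{constr:A-model}
Let $X$ be a connected smooth projective variety with a morphism to $B$.
Choose a homogeneous basis $\phi_0=1,\phi_1,\dots,\phi_n$ of $H^{\mathrm{even}}(X,\bbC)$, with dual coordinates $t=(t_i)$.
Let $\NE(X)$ be the monoid of effective classes in $H_2(X,\bbZ)$ modulo torsion, and let $t\cdot d$ denote the pairing of $d\in\NE(X)$ with the degree two part of $\sum t_i\phi_i$.
Let $\cA_X$ be the ring of finite sums of homogeneous formal series
\[f=\sum_{d\in\NE(X)}f_d(t)\,\be^d,\qquad f_d\in\bbC[t],\]
where $\deg t_i=2-\deg\phi_i$ and $\deg\be^d=2c_1(X)\cdot d$.
The symbol $\be^d$ stands for $Q^de^{t\cdot d}$, where $Q$ is the Novikov variable.
The ring $\cA_X$ is a domain.
By the string, divisor and dimension axioms, it contains the structure constants of the big quantum product $\star$ on $H^*(X,\bbC)$.

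Let $\bbk_X$ be an algebraic closure of $\Frac\cA_X$, and consider the expansion map
\begin{equation}\label{eq:taylor}
\cA_X\longrightarrow\bbk_X\dbb{T,s},\qquad f\longmapsto\sum_d f_d(t+s)\,e^{s\cdot d}\,T^{h\cdot d}\,\be^d.
\end{equation}
We define $\cF(X/B)$ to be $H^*(X,\bbC)\otimes\bbk_X\dbb{T,s,u}$, with the Poincar\'e pairing and the connection
\[\nabla_{\partial_{s_i}}=\partial_{s_i}+u^{-1}\phi_i\star,\qquad
\nabla_{T\partial_T}=T\partial_T+u^{-1}h\star,\qquad
\nabla_{u\partial_u}=u\partial_u-u^{-1}E\star+\tfrac12(\deg-\dim X).\]
Here $E=c_1(X)+\sum_i\frac12(\deg t_i)\,t_i\phi_i$, and all matrix entries are expanded by \eqref{eq:taylor}.
The same formulas without $T$ define $\cF(X)$ over $\bbk_X\dbb{s}$.
\end{construction}

Since $\mu(\partial_{s_i})(1)=\phi_i$, the map $\mu$ is injective.
Only classes with $h\cdot d=0$ contribute at $T=0$, so by the divisor axiom $\mathrm H$ is the cup product with $h$.
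We call a block \emph{horizontal} if $\mathrm H^{\dim B}$ is nonzero on its fiber.

Now let $\varphi\colon\tX\to X$ be the blowup along a connected smooth subvariety $\imath\colon Z\to X$ of codimension $c\ge2$, with exceptional divisor $D$.
Let $\tilde t$ be the coordinates on $H^{\mathrm{even}}(\tX,\bbC)$, let $\fq$ be a variable of degree $2c-2$, and consider the domain
\[\cS\coloneqq\bbC[\fq^{\pm1/(2c-2)}]\dbb{\NE(X)}\dbb{\tilde t}.\]
We map the Novikov monomials of $X$, $\tX$ and $Z$ of class $d$ to
\begin{equation}\label{eq:novikov}
Q^d,\qquad Q^{\varphi_*d}\fq^{-D\cdot d},\qquad Q^{\imath_*d}\fq^{-c_1(N_{Z/X})\cdot d/(c-1)}
\end{equation}
respectively, and write $\QDM$ for the resulting quantum $D$-modules.
We quote Iritani's theorem with the odd parameters set to zero.

\begin{theorem}[{\cite[Theorem 5.18]{Iritani}, see also \cite[\S2]{IritaniNotes}}]\label{thm:iritani}
There are homogeneous series $\tau\in H^{\mathrm{even}}(X)\otimes\cS$ and $\varsigma_0,\dots,\varsigma_{c-2}\in H^{\mathrm{even}}(Z)\otimes\cS$ of total degree two, such that the Jacobian of $\tilde t\mapsto(\tau,\varsigma_0,\dots,\varsigma_{c-2})$ is invertible over $\cS$, and there is an isomorphism over $\cS\dbb u$
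\[\QDM(\tX)\simeq\tau^*\QDM(X)\oplus\bigoplus_{j=0}^{c-2}\varsigma_j^*\QDM(Z).\]
It preserves the parity, the pairing, and the connection in the directions $\partial_{\tilde t_i}$, $u\partial_u$ and $\xi Q\partial_Q$ for $\xi\in H^2(X)$.
\end{theorem}

\begin{proposition}\label{prop:blowup}
Up to stable isomorphism, the blocks of $\cF(\tX/B)$ are the blocks of $\cF(X/B)$ together with $c-1$ copies of the blocks of $\cF(Z/B)$.
\end{proposition}

\begin{proof}
Let $\bar\tau$ and $\bar\varsigma_j$ be obtained from $\tau$ and $\varsigma_j$ by setting $Q^d=0$ whenever $h\cdot d>0$.
Define homomorphisms to $\cS$ from $\cA_{\tX}$, from $\cA_X$, and for each $j$ from $\cA_Z$, as follows.
Substitute $\tilde t$, $\bar\tau$ and $\bar\varsigma_j$ respectively for $t$, and send $\be^d$ to the monomial \eqref{eq:novikov} times $e^{t\cdot d}$.
The exponentials make sense, because by homogeneity the constant terms of $\bar\tau\cdot d$ and $\bar\varsigma_j\cdot d$ lie in $\bbC$.
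For $X$ and $Z$, only finitely many classes $d$ contribute to a given power of $Q$.
For $\tX$, homogeneity shows that only finitely many contribute to a given monomial in $Q$ and $\tilde t$.

These homomorphisms are injective.
For $\tX$, this holds because the monomial \eqref{eq:novikov} determines $d$.
For the others, let $x$ denote the components of $(\bar\tau,\bar\varsigma_0,\dots,\bar\varsigma_{c-2})$ minus their values at $Q=\tilde t=0$.
Since the Jacobian is invertible, we may use $x$ as coordinates on $\cS$ in place of $\tilde t$.
The coefficient of each power of $Q$ in the image of $f$ is then a finite sum of polynomials in $x$ times distinct exponentials $e^{x\cdot d}$.
It vanishes only if all the $f_d$ involved vanish.
We therefore obtain embeddings of $\bbk_{\tX}$, $\bbk_X$ and $\bbk_Z$ into an algebraic closure $\bbk$ of $\Frac\cS$.

Apply to Theorem \ref{thm:iritani} the homomorphism $\cS\to\bbk\dbb{T,\tilde s}$ given by $\tilde t\mapsto\tilde t+\tilde s$ and $Q^d\mapsto T^{h\cdot d}Q^d$.
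It intertwines $hQ\partial_Q$ with $T\partial_T$.
It sends $\tau$ to $\bar\tau+f(T,\tilde s)$ and $\varsigma_j$ to $\bar\varsigma_j+f_j(T,\tilde s)$, where $f$ and $f_j$ are submersions.
After base change along the above embeddings, we get
\[\cF(\tX/B)\simeq f^*\cF(X/B)\oplus\bigoplus_{j=0}^{c-2}f_j^*\cF(Z/B).\]

It remains to see that no two of these $c$ summands share an eigenvalue of $\mathrm K$.
Let $x_0$ be the coordinate dual to the unit class of one summand.
By the string axiom, $\mathrm K+x_0$ is independent of $x_0$ on that summand, while $\mathrm K$ is independent of $x_0$ on any other.
The resultant of the two characteristic polynomials is thus a polynomial in $x_0$ with leading coefficient $\pm1$, so it is nonzero.
\end{proof}

\subsection{The comparison theorem}

Let $V$ be the $\bbQ$-vector space with basis the stable isomorphism classes of horizontal blocks.
For a connected smooth projective variety $X$ with a morphism to $B$, let $\fa(X)\in V$ be the sum of the horizontal blocks of $\cF(X/B)$.
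We extend $\fa$ additively to disjoint unions.

\begin{proposition}\label{prop:measure}
The element $\fa(X)$ depends only on the class in $R(\bbC(B))$ of the generic fiber of $X\to B$.
\end{proposition}

\begin{proof}
Proposition \ref{prop:blowup} gives $\fa(\tX)=\fa(X)+(c-1)\fa(Z)$.
We first deduce that
\begin{equation}\label{eq:projective-bundle}
\fa(\bbP(\mathcal V))=c\,\fa(Z)
\end{equation}
for any vector bundle $\mathcal V$ of rank $c\ge2$ on a smooth projective $Z$.
Embed $Z$ in $\bbP(\mathcal V\oplus\cO)$ as the section with normal bundle $\mathcal V$, and consider
\[Z\times\{0\}\ \subset\ Z\times\bbP^1\ \subset\ W\coloneqq\bbP(\mathcal V\oplus\cO)\times\bbP^1.\]
The blowup of $W$ along the product of the two ideals can be computed in two ways.
We may blow up $Z\times\{0\}$ and then the strict transform of $Z\times\bbP^1$.
Or we may blow up $Z\times\bbP^1$ and then the preimage $\bbP(\mathcal V)$ of $Z\times\{0\}$, which has codimension two.
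Hence
\[c\,\fa(Z)+(c-1)\fa(Z\times\bbP^1)=(c-1)\fa(Z\times\bbP^1)+\fa(\bbP(\mathcal V)),\]
which proves \eqref{eq:projective-bundle}.

By Bittner's theorem \cite[Theorem 5.1]{Bittner}, in its projective form, $K_0(\Var_B)$ is generated by smooth projective varieties with a morphism to $B$, subject to the relations $[\emptyset]=0$ and $[\tX]-[D]=[X]-[Z]$.
So $\fa$ extends to an additive map $K_0(\Var_B)\to V$.
By \eqref{eq:projective-bundle}, it kills the multiples of $[\bbP^1]-2=\bbL-1$.
The classes supported over a proper closed subset of $B$ are spanned by smooth projective varieties that do not dominate $B$.
On these $h^{\dim B}=0$, so $\fa$ kills them too.
Therefore $\fa$ factors through $R(\bbC(B))$.
\end{proof}

\begin{theorem}[Motivic comparison]\label{thm:comparison}
Let $X\to B$ and $Y\to B$ be surjective morphisms from connected smooth projective varieties, whose generic fibers have the same class in $R(\bbC(B))$.
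\begin{enumerate}[wide]
\item $\cF(X/B)$ and $\cF(Y/B)$ have the same horizontal blocks, up to stable isomorphism.
\item If $K_X$ and $K_Y$ are nef over $B$, then $\cF(X/B)$ and $\cF(Y/B)$ are generically isomorphic, and so are $\cF(X)$ and $\cF(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Proposition \ref{prop:measure}.

For (2), every effective class with $h\cdot d=0$ satisfies $c_1(X)\cdot d\le0$.
By the dimension axiom, the product at $T=0$ satisfies $H^i\star H^j\subset H^{\ge i+j}$.
Since $E-t_0\in H^{\ge2}$, the operator $\mathrm K+t_0$ is nilpotent.
So $\cF(X/B)$ is a single block, and it is horizontal because $X\to B$ is surjective.
The same holds for $Y$.
By (1) and Lemma \ref{lem:destabilize}, $\cF(X/B)$ is the pullback of $\cF(Y/B)$ along an invertible substitution $s'=f(T,s)$, over some field $\bbk$.

Now extend scalars from $\bbk\dbb T$ to an algebraic closure of $\bbk(\!(T)\!)$, forget the $T$-direction, and use $s'-f(T,0)$ as coordinates for $Y$.
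The two sides become the base changes of $\cF(X)$ and $\cF(Y)$ along the maps $\cA_X\to\bbk\dbb T$ and $\cA_Y\to\bbk\dbb T$ obtained by evaluating \eqref{eq:taylor} at $s=0$ and at $s'=f(T,0)$.
These maps are injective.
Indeed, the leading coefficient in $T$ of the image of a nonzero series is the sum of its terms with minimal $h\cdot d$.
This proves the last claim.
\end{proof}

\section{Wall-crossing on genus one curves}

In this section we work over a field $F$ of characteristic zero.

\subsection{Twisted flag varieties}

Let $P\to S$ be a fiber product of Severi-Brauer schemes of relative dimensions $n_1-1,\dots,n_m-1$.
We set $e(P)\coloneqq[P]/(n_1\cdots n_m)\in R(S)$.
The following argument is well known; see \cite{Kollar} for conics.

\begin{lemma}\label{lem:SB}
The class $e(P)$ depends only on the collection of field-valued points of $S$ that lift to $P$.
\end{lemma}

\begin{proof}
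Suppose the same points lift to $P$ and to $P'$.
Then every fiber of $P\times_SP'\to P$ is a product of projective spaces, so $e(P)e(P')=e(P)$ by Remark \ref{rem:pointwise}(1).
By symmetry, this product also equals $e(P')$.
\end{proof}

Let $A$ be a central simple $F$-algebra of degree $n$, and let $\nu=(\nu_1,\dots,\nu_l)$ be nonnegative integers with sum $|\nu|=n$.
Let $\Fl_\nu(A)$ be the corresponding twisted form of the variety of flags with successive quotients of dimensions $\nu_j$.
It has a rational point if and only if the index of $A$ divides every $\nu_j$.

\begin{lemma}\label{lem:flags}
If $A$ and $A'$ have degree $n$ and generate the same subgroup of $\Br(F)$, then $[\Fl_\nu(A)]=[\Fl_\nu(A')]$ in $R(F)$.
\end{lemma}

\begin{proof}
Put $Y=\Fl_\nu(A)$ and $Y'=\Fl_\nu(A')$, with classes $y$ and $y'$, and let $\chi=n!/\prod\nu_j!$.
We prove the lemma by induction on $n$, over all fields at once, together with the following claim:
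$y$ is a root of $\prod_{j=0}^\chi(x-j)$, and it is a root of $\prod_{j=1}^\chi(x-j)$ if $Y(F)\neq\emptyset$.
We may assume that $Y$ is not a point.
Note that $A$ and $A'$ have the same index over every extension of $F$.

Suppose first that $A=M_m(D)$ with $D$ a division algebra and $m\ge2$.
The Bia\l ynicki-Birula decomposition for the split diagonal torus (see \cite{Karpenko}) gives
\[y=\sum_{\substack{\nu=\nu^1+\dots+\nu^m\\|\nu^j|=n/m}}\ \prod_{j=1}^m[\Fl_{\nu^j}(D)].\]
The same formula holds for $A'$, so $y=y'$ by induction.
Also by induction, the classes on the right generate a finite product of copies of $\bbQ$, and in each factor $y$ is an integer between $0$ and $\chi$.
If $Y(F)\ne\emptyset$, then $n/m$ divides all $\nu_j$, so one term of the sum equals $1$.
The claim follows.

Now suppose that $A$ is a division algebra, so that $Y(F)=\emptyset$.
Over the residue field of any point of $Y$ or $Y'$, we are in the previous case and $Y$ has a rational point.
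Applying Remark \ref{rem:pointwise}(1) to $Y$ and $Y'$ and pushing forward to $\Spec F$, we get
\[y\prod_{j=1}^\chi(y-j)=0,\qquad y(y-y')=y'(y-y')=0.\]
The first equation is the claim, and it holds for $y'$ as well.
So $\bbQ[y,y']$ is a reduced ring.
Since $(y-y')^2=0$, we conclude that $y=y'$.
\end{proof}

\begin{lemma}\label{lem:weil}
Let $F'/F$ be a finite extension and $Y$ a quasi-projective $F'$-variety.
The class in $R(F)$ of the Weil restriction $\Res_{F'/F}Y$ depends only on the class of $Y$ in $R(F')$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the finite \'etale $F$-scheme whose geometric points are the subsets $I$ of the set of embeddings $F'\to\overline F$.
Give $R(\Sigma)$ the convolution product induced by disjoint union of subsets.
It is graded by $|I|$, so the elements with constant term $1$ form a uniquely divisible group $G$.
Let $\rho(Y)\in G$ be the class of the $\Sigma$-scheme with fiber $\prod_{\iota\in I}Y^\iota$ over $I$.
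For $Y_0\subset Y$ closed, we have $\rho(Y)=\rho(Y_0)\rho(Y\setminus Y_0)$.
Moreover $\rho(\bbA^1\times Y)=\rho(Y)$, since the first scheme is a vector bundle over the second.
So $\rho$ factors through a homomorphism from the additive group $R(F')$ to $G$.
Its component of top degree is the Weil restriction.
\end{proof}

\subsection{Twisted Quot schemes}

Let $M$ be a smooth projective curve over $F$, and let $\alpha\in\Br(M)$.
For an $\alpha$-twisted vector bundle $\mathcal V$, let $\Quot^i(\mathcal V)\to\Sym^iM$ be the scheme of its quotients of length $i$.
Set
\[Z(\mathcal V)\coloneqq\sum_{i\ge0}[\Quot^i(\mathcal V)]\,z^i\ \in\ \prod_{i\ge0}R(\Sym^iM)\,z^i,\]
where multiplication is induced by the addition of divisors.

\begin{proposition}\label{prop:quot}
There is a series $Z_\alpha$ with constant term $1$ such that
\begin{enumerate}[wide]
\item for every field extension $F'/F$ and every $\alpha$-twisted bundle $\mathcal V$ of rank $\rho\ge0$ on $M_{F'}$, the series $Z(\mathcal V)$ is the base change of $Z_\alpha^{\,\rho}$, and
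\item $Z_\alpha$ depends only on the subgroup of $\Br(M)$ generated by $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
To a subsheaf of $\mathcal V'\oplus\mathcal V''$ of finite colength, associate its intersection $W'$ with $\mathcal V'$ and its image $W''$ in $\mathcal V''$.
As in \cite{Bifet}, this stratifies the Quot scheme into vector bundles, with fibers $\Hom(W'',\mathcal V'/W')$, over products of Quot schemes.
Hence $Z(\mathcal V'\oplus\mathcal V'')=Z(\mathcal V')Z(\mathcal V'')$.

The fiber of $\Quot^i(\mathcal V)$ over a divisor $\Delta$ depends only on $\mathcal V|_\Delta$, and on an artinian scheme two $\alpha$-twisted bundles of equal rank are isomorphic.
By Remark \ref{rem:pointwise}(1), $Z(\mathcal V)$ depends only on the rank of $\mathcal V$.
Choose an $\alpha$-twisted bundle $\mathcal V_0$ of rank $n>0$ on $M$, and put $Z_\alpha\coloneqq Z(\mathcal V_0)^{1/n}$.
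Then $Z(\mathcal V)^n=Z(\mathcal V^{\oplus n})=Z(\mathcal V_0^{\oplus\rho})=Z_\alpha^{\,n\rho}$.
Roots of series with constant term $1$ are unique in a $\bbQ$-algebra, so (1) follows.

For (2), let $\alpha'$ generate the same subgroup.
We may choose $\mathcal V_0$ and $\mathcal V_0'$ of the same rank $n$, and compare their Quot schemes over each point of $\Sym^iM$.
After replacing $F$ by the residue field, such a point is a divisor $\sum m_jx_j$, where the $x_j$ are distinct closed points with residue fields $F_j$.
By Remark \ref{rem:pointwise}(2), the fiber has the class of $\prod_j\Res_{F_j/F}Y_j$, where $Y_j$ is the variety of quotients of length $m_j$ supported at the tautological $F_j$-point.

The variety $Y_j$ is the twist by $A_j\coloneqq\End(\mathcal V_0)|_{x_j}$ of the variety of submodules of colength $m_j$ in $F_j\dbb x^n$.
The latter is a finite union of $\GL_n\dbb x$-orbits.
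Each orbit maps equivariantly onto a flag variety of $\GL_n$, and the fibers are homogeneous under a unipotent group.
So the fibers remain affine spaces after twisting.
Hence $[Y_j]=\sum_\nu[\Fl_\nu(A_j)]$ in $R(F_j)$, for a list of types $\nu$ that depends only on $n$ and $m_j$.
We conclude by Lemmas \ref{lem:flags} and \ref{lem:weil}.
\end{proof}

\subsection{Stable pairs}

Let $C$ be a genus one curve over $F$, by which we mean a smooth, projective and geometrically connected one.
Let $\Pic^d$ be the degree $d$ component of its Picard scheme.
Tensor product of line bundles makes
\[\bR\coloneqq\bigoplus_{d\ge0}R(\Pic^d)\]
a commutative $\bbQ$-algebra.
For $d\ge1$, the map $\Sym^dC\to\Pic^d$ is a Severi-Brauer scheme of relative dimension $d-1$.
We set
\[p_d\coloneqq e(\Sym^dC)=\tfrac1d[\Sym^dC]\in R(\Pic^d).\]
Let $\alpha_m\in\Br(\Pic^m)$ be the obstruction to the existence of a Poincar\'e bundle.
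Let $Z_m(z)\in\bR\dbb z$ be the pushforward of $Z_{\alpha_m}$ along the sum maps $\Sym^i(\Pic^m)\to\Pic^{im}$.

\begin{definition}\label{def:Omega}
For $r,d\ge1$ and $i=\gcd(r,d)$, let $\Omega_{r,d}\in R(\Pic^d)$ be $\frac1i$ times the coefficient of $z^i$ in $\log Z_{d/i}(z)$.
\end{definition}

The \emph{class} of a sheaf on $C$ is the pair (rank, degree).
Its \emph{slopes} are those of its Harder-Narasimhan factors, torsion sheaves having slope $\infty$.

Let $v=(r_v,d_v)$ be a pair of coprime positive integers.
We recall Atiyah's classification in its Fourier-Mukai form \cite{Atiyah,Bridgeland,Caldararu}.
The determinant identifies the moduli space of geometrically stable bundles of class $v$ with $\Pic^{d_v}$.
The universal bundle is twisted by a class $\alpha_v\in\Br(\Pic^{d_v})$.
It induces an equivalence $\Phi_v$ from $D^b(C)$ to the derived category of $\pm\alpha_v$-twisted sheaves on $\Pic^{d_v}$, compatible with base change.
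Under $\Phi_v$, semistable bundles of class $iv$ correspond to torsion sheaves of length $i$, and the determinant corresponds to the sum of the support.

The determinant of the universal bundle is a twisted Poincar\'e bundle, so $\alpha_{d_v}=r_v\alpha_v$.
Its pushforward to $\Pic^{d_v}$ has rank $d_v$, so $d_v\alpha_v=0$.
Therefore $\alpha_v$ and $\alpha_{d_v}$ generate the same subgroup, and Proposition \ref{prop:quot}(2) gives
\begin{equation}\label{eq:rank-independent}
Z_{\pm\alpha_v}=Z_{\alpha_{d_v}}.
\end{equation}

Let $\theta=d_v/r_v$.
For a class $\gamma$, consider pairs $(\mathcal E,\phi)$ with $\mathcal E$ a sheaf of class $\gamma$ and $\phi\colon\cO\to\mathcal E$.
We define three moduli spaces of pairs by the following conditions.
\[
\begin{array}{c|c|c}
&\text{slopes of }\mathcal E&\text{slopes of }\coker\phi\\\hline
P^+_\theta(\gamma)&\le\theta&>\theta\\
P^0_\theta(\gamma)&<\theta&>\theta\\
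P^-_\theta(\gamma)&<\theta&\ge\theta
\end{array}
\]
In each case, either $\mathcal E=0$ or $\phi$ is injective.
The conditions are open and bounded.
The pairs have no automorphisms, since $\Hom(\coker\phi,\mathcal E)=0$.
So these are algebraic spaces of finite type, and the determinant gives them classes in $\bR$.
We write $P^\bullet_\theta\coloneqq\sum_\gamma[P^\bullet_\theta(\gamma)]\,x^\gamma\in\bR\dbb{x_1,x_2}$.

For $\gamma=(r,d)$ and $w=(r_w,d_w)$, set
\[\kappa(\gamma,w)\coloneqq2(d\,r_w-r\,d_w)+d_w.\]
For $r_w,d_w\ge1$, define an $\bR$-linear operator by $D_w(x^\gamma)\coloneqq\kappa(\gamma,w)\,\Omega_w\,x^{\gamma+w}$.

\begin{proposition}[Wall-crossing]\label{prop:wall}
We have $P^+_\theta=\exp\big(\sum_{i\ge1}D_{iv}\big)P^-_\theta$.
\end{proposition}

\begin{proof}
For $\gamma=(r,d)$, put $\rho^+(\gamma)=d\,r_v-(r-1)d_v$ and $\rho^-(\gamma)=r\,d_v-d\,r_v$.
We claim that
\begin{equation}\label{eq:strata}
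P_\theta^\pm=\sum_\gamma[P^0_\theta(\gamma)]\,x^\gamma\,Z_{d_v}(x^v)^{\rho^\pm(\gamma)}.
\end{equation}
The numbers $\rho^\pm(\gamma)$ are unchanged by $\gamma\mapsto\gamma+v$, and $\rho^+(\gamma)-\rho^-(\gamma)=\kappa(\gamma,v)$.
Moreover $\kappa(\gamma,v)\log Z_{d_v}(x^v)=\sum_i\kappa(\gamma,iv)\,\Omega_{iv}\,x^{iv}$.
So the claim implies the proposition.

Let $(\mathcal E,\phi)$ be a point of $P^+_\theta$, and let $S\subset\mathcal E$ be the Harder-Narasimhan factor of slope $\theta$, of class $iv$ with $i\ge0$.
The induced pair $(\mathcal E',\phi')$ with $\mathcal E'=\mathcal E/S$ lies in $P^0_\theta$.
We stratify by $i$, and compute the fiber over a field-valued point $(\mathcal E',\phi')$ of $P^0_\theta(\gamma)$.

The cone $I$ of $\phi'$ is either $\cO[1]$ or a sheaf with slopes $>\theta$.
Since $\theta>0$, for every stable $S'$ of class $v$ the complex $\mathrm{RHom}(I,S')$ is concentrated in degree one, where it has dimension $\rho^+(\gamma)$.
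Hence $\Phi_v(I)=\mathcal V[1]$ for a twisted bundle $\mathcal V$ of rank $\rho^+(\gamma)$.
Extensions of $\mathcal E'$ by $S$, together with a lift $\phi$ of $\phi'$, are classified by $\Ext^1(I,S)=\Hom(\mathcal V,\Phi_vS)$.
For $S'$ stable of slope $\le\theta$ over the algebraic closure, we have an exact sequence
\[0\longrightarrow\Hom(\coker\phi,S')\longrightarrow\Hom(S,S')\longrightarrow\Ext^1(I,S').\]
It shows that $\coker\phi$ has slopes $>\theta$ if and only if $\mathcal V\to\Phi_vS$ is surjective.
The construction works in families, so it gives a morphism from $\Quot^i(\mathcal V)$ to the fiber which is bijective on field-valued points.
Since $\det\mathcal E=\det\mathcal E'\otimes\det S$, formula \eqref{eq:strata} for $P^+_\theta$ follows from Proposition \ref{prop:quot}(1), \eqref{eq:rank-independent} and Remark \ref{rem:pointwise}.

Now let $(\mathcal E,\phi)$ be a point of $P^-_\theta$, let $S$ be the Harder-Narasimhan quotient of $\coker\phi$ of slope $\theta$, and let $\mathcal E'=\ker(\mathcal E\to S)$.
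Then $(\mathcal E',\phi)$ lies in some $P^0_\theta(\gamma)$, and $\mathcal W=\Phi_v(\mathcal E')$ is a twisted bundle of rank $\rho^-(\gamma)$.
Extensions of $S$ by $\mathcal E'$ are classified by
\[\Ext^1(S,\mathcal E')=\Hom\big(\mathcal W^\vee,\ \mathcal{E}xt^1(\Phi_vS,\cO)\big).\]
An extension has slopes $<\theta$ if and only if $\Hom(S',S)\to\Ext^1(S',\mathcal E')$ is injective for all stable $S'$ of class $v$.
This says that the corresponding map from $\mathcal W^\vee$ is surjective.
So the fiber is described by $\Quot^i(\mathcal W^\vee)$, and \eqref{eq:strata} follows as before.
\end{proof}

Let $\beta$ be the function of period one with $\beta(y)=y(1-y)$ for $0\le y\le1$.

\begin{proposition}\label{prop:universal}
For $r,d\ge1$ there is a polynomial $\omega_{r,d}\in\bbQ[X_1,\dots,X_d]$, independent of $F$ and $C$, such that $\Omega_{r,d}=\omega_{r,d}(p_1,\dots,p_d)$.
It is homogeneous of weight $d$ when $X_k$ has weight $k$, and
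\begin{equation}\label{eq:universal}
\omega_{r,d}=X_d+\frac d2\sum_{k=1}^{d-1}\Big(\beta\big(\tfrac{rk}d\big)-\beta\big(\tfrac kd\big)\Big)X_kX_{d-k}+(\text{terms of degree}\ge3).
\end{equation}
\end{proposition}

\begin{proof}
Fix $(r,d)$, and consider only classes of rank $\le r$ and degree $\le d$.
Let $\theta_1<\dots<\theta_l$ be the numbers $d'/r'$ with $1\le r'\le r$ and $1\le d'\le d$.
For any pair in our moduli spaces, $\mathcal E$ has slopes $\ge0$ and $\coker\phi$ has slopes $>0$.
So all of their slopes lie in $\{0,\theta_1,\dots,\theta_l,\infty\}$, and therefore $P^+_{\theta_j}=P^-_{\theta_{j+1}}$.
At the two ends, $P^-_{\theta_1}$ consists of $\mathcal E=0$ and $\mathcal E=\cO$, while $P^+_{\theta_l}$ consists of $\mathcal E=0$ and the line bundles with a nonzero section.
By Proposition \ref{prop:wall}, the coefficient of $x^{(r,d)}$ in
\[\exp\Big(\sum_{d_w/r_w=\theta_l}D_w\Big)\cdots\exp\Big(\sum_{d_w/r_w=\theta_1}D_w\Big)\big(x^{(0,0)}+x^{(1,0)}\big)\]
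equals $d\,p_d$ if $r=1$, and vanishes if $r\ge2$.

For $r=1$ this reads $\Omega_{1,d}=p_d$, and we set $\omega_{1,d}=X_d$.
For $r\ge2$, the terms with a single operator $D_w$ contribute $d\,\Omega_{r,d}-d\,\Omega_{r-1,d}$.
The other terms are rational multiples of products of at least two classes $\Omega_w$ whose degrees add up to $d$.
This recursion defines $\omega_{r,d}$, and shows that its linear part is $X_d$.

It remains to compute the terms with two operators.
We apply first $D_{(n,k)}$ and then $D_{(\rho-n,d-k)}$, where $\rho=r$ if we start from $x^{(0,0)}$ and $\rho=r-1$ if we start from $x^{(1,0)}$.
The ordering of slopes means that $n\ge y\coloneqq k\rho/d$.
Set
\[A^\pm_\rho(k)\coloneqq\sideset{}{'}\sum_{y\le n\le\rho-1}k\big(\pm(d-k)-2d(n-y)\big),\]
where the prime means that a term with $n=y$ is counted with weight $\frac12$.
By the definition of $\kappa$, modulo terms of degree $\ge3$ we have
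\begin{equation}\label{eq:recursion}
d(\omega_{r,d}-\omega_{r-1,d})+\sum_{k=1}^{d-1}\big(A^+_r(k)-A^-_{r-1}(k)\big)X_kX_{d-k}=0.
\end{equation}
Let $G(y)\coloneqq\sum_{1\le n\le y}(y-n)=\frac12\big(y^2-y+\beta(y)\big)$.
Then
\begin{align*}
A^\pm_\rho(k)+A^\pm_\rho(d-k)&=\pm k(d-k)(\rho-1)-2d\big(k\,G(\rho-y)+(d-k)\,G(y)\big)\\
&=k(d-k)\big(\pm(\rho-1)+2\rho-\rho^2\big)-d^2\beta(k\rho/d).
\end{align*}
The factor $\pm(\rho-1)+2\rho-\rho^2$ equals $-r^2+3r-1$ both for $(+,\rho=r)$ and for $(-,\rho=r-1)$.
So \eqref{eq:recursion} becomes
\[\omega_{r,d}-\omega_{r-1,d}=\frac d2\sum_{k=1}^{d-1}\Big(\beta\big(\tfrac{rk}d\big)-\beta\big(\tfrac{(r-1)k}d\big)\Big)X_kX_{d-k}\]
modulo terms of degree $\ge3$.
Summing over $r$ gives \eqref{eq:universal}.
\end{proof}

\section{Application to Fourier-Mukai partners}

\subsection{Classes of Picard varieties}

Let $C$ be a genus one curve over $F$, and let $\Lambda$ be a line bundle on $C$ of degree $N\ge1$.
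For an extension $F'/F$, we call a point of $\Pic^k(F')$ \emph{unobstructed} if it comes from a line bundle on $C_{F'}$.
For $k\ge1$, these are the points that lift to $\Sym^kC$.
Set
\[\sigma(k)\coloneqq\tfrac1k[\Sym^kC]\in R(F).\]
Tensoring with $\Lambda$ preserves unobstructed points, so $\sigma(k+N)=\sigma(k)$ by Lemma \ref{lem:SB}.
We regard $\sigma$ as a function on $\bbZ/N$.

If $a\ge1$ is prime to $N$, then $\alpha_a$ is killed by both $a$ and $a+N$, so it vanishes.
Thus $\Pic^a$ carries a Poincar\'e bundle, and
\begin{equation}\label{eq:sigma-unit}
\sigma(a)=[\Pic^a],\qquad\text{in particular}\quad\sigma(1)=[C].
\end{equation}

\begin{lemma}\label{lem:sigma}
Let $b$ be prime to $N$.
\begin{enumerate}[wide]
\item We have $\sigma(-k)=\sigma(k)$.
\item For $m\ge2$, we have $\sigma(bk_1)\cdots\sigma(bk_m)=\sigma(k_1)\cdots\sigma(k_m)$.
\item If $k_1+\dots+k_m=N$ with all $k_j\ge1$, then the restriction of $p_{k_1}\cdots p_{k_m}$ to the point $\Lambda\in\Pic^N(F)$ is $\sigma(k_1)\cdots\sigma(k_{m-1})$.
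\item The curve $C'=\Pic^b$ carries a line bundle of degree $N$, and its function $\sigma'$ is given by $\sigma'(k)=\sigma(bk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix in $\GL_m(\bbZ)$ sending $(k_j)$ to $(k_j')$ defines an isomorphism $\prod\Pic^{k_j}\simeq\prod\Pic^{k'_j}$, which preserves the tuples of unobstructed points.
So $\prod\sigma(k_j)=\prod\sigma(k_j')$ by Lemma \ref{lem:SB}.
The case $m=1$ gives (1).
For (2), we are reduced to $(k_j)=(g,0,\dots,0)$.
A matrix with first column $(b,N,0,\dots,0)$ sends this vector to one congruent to $(bg,0,\dots,0)$ modulo $N$.

For (3), the fiber of $\prod_{j\le m}\Pic^{k_j}\to\Pic^N$ over $\Lambda$ is $\prod_{j<m}\Pic^{k_j}$.
On this fiber, the last coordinate is unobstructed whenever the others are, so Lemma \ref{lem:SB} applies.

For (4), Abel's theorem gives an isomorphism $\Pic^k_{C'}\simeq\Pic^{bk}_C$, which sends a divisor on $C'$ to its sum in the Picard scheme of $C$.
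For any extension $F'/F$, the Poincar\'e bundle induces an equivalence $D^b(C'_{F'})\simeq D^b(C_{F'})$.
Taking ranks and determinants, we get an isomorphism of Grothendieck groups
\[\bbZ\oplus\Pic(C'_{F'})\simeq\bbZ\oplus\Pic(C_{F'}),\]
compatible with further field extensions.
Over an algebraic closure it sends $(0,\ell)$ to $(k,\ell')$, where $\ell\in\Pic^k_{C'}$ and $\ell'\in\Pic_C^{bk}$ correspond under Abel's isomorphism.
Hence an $F'$-point $\ell$ is unobstructed if and only if $\ell'$ is.
Taking $\ell'=\Lambda^{\otimes b}$ gives a line bundle of degree $N$ on $C'$, and Lemma \ref{lem:SB} gives $\sigma'(k)=\sigma(bk)$.
\end{proof}

\begin{lemma}\label{lem:bernoulli}
Let $f\colon\bbZ/N\to\bbQ$ be an even function with $\sum_kf(k)=0$.
If $\sum_k\beta(rk/N)f(k)=0$ for all $r$, then $f=0$.
\end{lemma}

\begin{proof}
Put $\hat f(r)=\sum_kf(k)\cos(2\pi rk/N)$.
From the Fourier expansion
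\[\beta(y)=\frac16-\sum_{n\ge1}\frac{\cos(2\pi ny)}{\pi^2n^2},\]
we obtain $\sum_{n\ge1}\hat f(nr)/n^2=0$ for all $r$.
Choose $r$ with $|\hat f(r)|$ maximal.
Then $|\hat f(r)|\le(\pi^2/6-1)|\hat f(r)|$, so $\hat f=0$.
Since $f$ is even, $f=0$.
\end{proof}

\subsection{Fourier-Mukai invariance}

\begin{theorem}[Derived equivalent curves]\label{thm:curves}
Let $C$ and $C'$ be genus one curves over a field $F$ of characteristic zero.
If $D^b(C)\simeq D^b(C')$ over $F$, then $[C]=[C']$ in $R(F)$.
\end{theorem}

\begin{proof}
Let $N$ be the index of $C$, and let $\Lambda$ be a line bundle of degree $N$.
By the theorem of Antieau, Krashen and Ward \cite{AKW}, the curve $C'$ is isomorphic to $\Pic^a$ for some $a$ prime to the period of $C$.
The period and the index have the same prime factors, so $a$ is prime to $N$.
By \eqref{eq:sigma-unit}, we have to show that $\sigma(a)=\sigma(1)$.

For $r\in\bbZ/N$, put
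\[\mathsf B(r)\coloneqq\sum_{k\in\bbZ/N}\beta(rk/N)\,\sigma(k)\in R(F).\]
Let $r,r'\ge1$ with $r'\equiv ar\pmod N$.
Then $\gcd(r,N)=\gcd(r',N)$, so $\Omega_{r,N}=\Omega_{r',N}$ by Definition \ref{def:Omega}.
Restrict this equality to the point $\Lambda$.
By Proposition \ref{prop:universal} and Lemma \ref{lem:sigma}(3), we get
\begin{equation}\label{eq:relation}
\mathsf B(r)-\mathsf B(ar)=\Theta\big(\sigma(1),\dots,\sigma(N)\big),
\end{equation}
where $\Theta$ is a polynomial over $\bbQ$ that depends only on $(r,r',N)$, and all of whose monomials have degree at least two.

Now apply \eqref{eq:relation} to the curve $\Pic^b$, for $b\in(\bbZ/N)^\times$.
By Lemma \ref{lem:sigma}(4), this replaces $\sigma(k)$ by $\sigma(bk)$.
By Lemma \ref{lem:sigma}(2), the right-hand side does not change.
Hence
\[\mathsf B(b^{-1}r)-\mathsf B(b^{-1}ar)=\mathsf B(r)-\mathsf B(ar).\]
The left-hand side sums to zero over $b\in(\bbZ/N)^\times$.
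We conclude that $\mathsf B(ar)=\mathsf B(r)$ for all $r$.

Finally, let $\lambda\colon R(F)\to\bbQ$ be any linear functional, and set $f(k)=\lambda(\sigma(ak)-\sigma(k))$.
This function is even by Lemma \ref{lem:sigma}(1), its values sum to zero, and
\[\sum_k\beta(rk/N)f(k)=\lambda\big(\mathsf B(a^{-1}r)-\mathsf B(r)\big)=0.\]
Lemma \ref{lem:bernoulli} gives $f(1)=0$.
Since $\lambda$ was arbitrary, $\sigma(a)=\sigma(1)$.
\end{proof}

By a \emph{genus one fibration} we mean a surjective morphism from a connected smooth complex projective variety to $B$ whose generic fiber is a genus one curve.

\begin{theorem}[Fourier-Mukai invariance]\label{thm:main}
Let $X\to B$ and $Y\to B$ be genus one fibrations whose generic fibers are derived equivalent over $\bbC(B)$.
\begin{enumerate}[wide]
\item $\cF(X/B)$ and $\cF(Y/B)$ have the same horizontal blocks, up to stable isomorphism.
\item If $K_X$ and $K_Y$ are nef over $B$, then $\cF(X/B)$ and $\cF(Y/B)$ are generically isomorphic, and so are the big quantum $D$-modules $\cF(X)$ and $\cF(Y)$.
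The isomorphisms preserve the Poincar\'e pairings.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:curves} with $F=\bbC(B)$, the generic fibers have the same class in $R(\bbC(B))$.
Now apply Theorem \ref{thm:comparison}.
\end{proof}

\end{document}
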